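\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\symgrp}[1]{\mathfrak{S}_{#1}}
\newcommand{\Sn}{\symgrp{n}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\numsyt}[1]{\mathsf{f}^{#1}}
\newcommand{\mull}{\mathsf{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
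\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{The Wronski map modulo $p$ and the simple modules\\ of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Karp and Purbhoo solved the inverse Wronski problem over $\CC$ by exhibiting a $\tau$-function whose coefficients are commuting elements of the group algebra of $\Sn$. Its eigenvalues on an irreducible representation sweep out a Schubert cell. We establish a modular version of this correspondence, for every prime $p$. We show that when the $n$-dimensional Schubert cells are reduced modulo $p$, in the coordinates supplied by the $\tau$-function, the connected components of the resulting variety correspond to the $p$-blocks of $\Sn$, and its irreducible components correspond to the simple modules. Every irreducible component is rational, and Grassmann duality permutes them by the Mullineux involution. Taking spectra gives a positive unitriangular isomorphism from the Grothendieck group of modular representations to the free abelian group on the components. Hence the decomposition matrix of $\Sn$ is a factor of the matrix which records how Schubert cells break up modulo $p$. As an application, we classify the components of the spectrum of the Gaudin elements in every characteristic. The proofs involve a smooth integral model of the Calogero--Moser space, its attracting cells, and formal characters.
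\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An irreducible complex variety defined by integer equations stays irreducible modulo all but finitely many primes. At the remaining primes it may fall into several pieces, and there is seldom a good description of them. This paper concerns a family of varieties from Schubert calculus whose pieces can be classified at every prime. The classification turns out to be that of the irreducible modular representations of the symmetric group $\Sn$.

Over $\CC$, the link between the two subjects is due to Mukhin, Tarasov, and Varchenko \cite{MTV09,MTV13}. They identified the spaces of polynomials with a prescribed Wronskian with the eigenspaces of a commutative subalgebra of $\CC[\Sn]$, the Bethe algebra. Karp and Purbhoo \cite{KP} made this explicit by writing down elements of the group algebra whose eigenvalues are the Pl\"ucker coordinates of the solutions. They used the positivity of these elements to study the solutions over the real numbers. Their elements also have integer coefficients, and we use this to study the solutions at a finite prime. When $p \le n$ the group algebra is no longer semisimple, and the Schubert cells split and run into one another. We show that these two degenerations match.

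\subsection{The Wronski map and the integral Bethe algebra}
\label{sec:setup}

Fix $n \ge 2$, and let $\nu$ be a partition of $n$ with at most $d$ parts. The \defn{Schubert cell} $\calX^\nu \simeq \CC^n$ consists of the subspaces $V \subseteq \CC[u]$ spanned by $d$ polynomials of degrees $\nu_i + d - i$. Sending $V$ to the monic Wronskian of a basis gives the \defn{Wronski map} $\Wr : \calX^\nu \to \calP_n$, where $\calP_n$ is the space of monic polynomials of degree $n$. It is finite, and its degree is the dimension $\numsyt{\nu}$ of the Specht module $S^\nu$.

Let $\Delta^\lambda(V)$ be the Pl\"ucker coordinates of $V$ with respect to the basis $u^j/j!$. Write $\s_\lambda$ for the Schur functions and $\p_j$ for the power sums. The \defn{normalized $\tau$-function} of $V$ is
\[
\tau_V := \sum_{\lambda \subseteq \nu} \Delta^\lambda(V)\, \s_\lambda \in \CC[\p_1, \dots, \p_n]\,,
\]
scaled so that $\p_1^n$ has coefficient $1$. We have $\tau_V(u,0,\dots,0) = \Wr(V)$. The top-degree part of the symmetric function $\tau_V$ is $\tau_\nu := \frac{n!}{\numsyt{\nu}}\s_\nu$.

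Let $\bT$ be the affine space of polynomials of total degree at most $n$ in the variables $\p_1, \dots, \p_n$, in which $\p_1^n$ has coefficient $1$. Through $V \mapsto \tau_V$ we regard the cells $\calX^\nu$, $\nu \vdash n$, as disjoint closed subvarieties of $\bT_\CC$. We extend the Wronski map to $\bT$ by $\Wr(\tau) := \tau(u,0,\dots,0)$.

Now let $z = (z_1, \dots, z_n)$ be indeterminates. For each partition $\mu$ with $|\mu| \le n$, put
\begin{equation}
\label{eq:epsilon}
\varepsilon^\mu := \sum_{\substack{J \subseteq [n], \\ |J| = |\mu|}} \ \sum_{\substack{\sigma \in \symgrp{J} \\ \text{of cycle type } \mu}} \sigma \prod_{i \notin J} z_i \ \in \ZZ[z][\Sn]\,.
\end{equation}
For instance, $\varepsilon^{1^j}$ is the elementary symmetric polynomial $e_{n-j}(z)$.

\begin{theorem}[{Karp and Purbhoo \cite[Theorem 1.3 and Section 4]{KP}}]
\label{thm:KP}
The elements $\varepsilon^\mu$ commute. For every $z \in \CC^n$, the eigenvalues of $\sum_\mu \varepsilon^\mu \p_\mu$ on $S^\nu_\CC$ are the functions $\tau_V$, where $V \in \calX^\nu$ and $\Wr(V) = (u+z_1)\dotsm(u+z_n)$. The dimension of a generalized eigenspace is the multiplicity of $V$ in the fibre of $\Wr$.
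\end{theorem}

Fix a prime $p$. Let $k := \overline{\mathbb{F}}_p$ and let $R$ be its ring of Witt vectors, a complete discrete valuation ring with $R/pR = k$. We identify an algebraic closure of $R[1/p]$ with $\CC$. Let $\bX^\nu$ be the closure of $\calX^\nu$ in $\bT_R$, and let $\bX$ be the union of these closures. The special fibre $\bX_k$ is our main object; its points are the reductions modulo $p$ of normalized $\tau$-functions.

Theorem~\ref{thm:KP} implies that $\bX = \Spec \bB$, where $\bB \subseteq R[z][\Sn]$ is the $R$-algebra generated by the $\varepsilon^\mu$ (see Lemma~\ref{lem:closure}). We call $\bB$ the \defn{integral Bethe algebra}. Each irreducible component $Z$ of $\bX_k$ is finite and surjective over $\calP_{n,k}$, and we write $\deg Z$ for the degree of the Wronski map on $Z$.

\subsection{Components and simple modules}
\label{sec:mainintro}

Every finite-dimensional $k[\Sn]$-module $M$ determines a cycle on $\bX_k$, as follows. Let $K := k(z)$ and $K_0 := K^{\Sn}$. The elements \eqref{eq:epsilon} commute with the diagonal action of $\Sn$ on $K \otimes M$. Hence they act on
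\[
\widetilde{M} := (K \otimes M)^{\Sn}\,,
\]
which is a $K_0$-vector space of dimension $\dim M$. The simple modules of the finite-dimensional algebra $\bB \otimes_{R[z]^{\Sn}} K_0$ are the function fields $k(Z)$ of the irreducible components of $\bX_k$. We define the \defn{spectral cycle} of $M$ by counting composition factors:
\[
\spc(M) := \sum_Z \,[\widetilde{M} : k(Z)] \cdot Z\,.
\]
Informally, $\spc(M)$ lists the eigenvalues of the Bethe algebra on $M$ for a generic Wronskian. The functor $M \mapsto \widetilde M$ is exact by Galois descent, so $\spc$ is defined on the Grothendieck group $G_0(k[\Sn])$.

A partition is \defn{$p$-regular} if no part occurs $p$ or more times. The simple $k[\Sn]$-modules $D^\lambda$ are indexed by the $p$-regular partitions of $n$. The \defn{decomposition numbers} are $d_{\nu\lambda} := [S^\nu_k : D^\lambda]$, and the \defn{Mullineux involution} $\mull$ is defined by $D^{\mull(\lambda)} \simeq D^\lambda \otimes \sgn$. We write $\unrhd$ for dominance order. Our main result is the following:

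\begin{theorem}
\label{thm:main}
Let $p$ be any prime. The irreducible components of $\bX_k$ are rational varieties $Z_\lambda$, indexed by the $p$-regular partitions $\lambda$ of $n$. They have the following properties.
\begin{enumerate}[(i)]
\item\label{main_iso} The map $\spc : G_0(k[\Sn]) \to \bigoplus_\lambda \ZZ \cdot Z_\lambda$ is an isomorphism.
\item\label{main_triangular} There are nonnegative integers $c_{\lambda\mu}$ such that
\[
\spc(D^\lambda) = Z_\lambda + \sum_{\mu \rhd \lambda} c_{\lambda\mu} Z_\mu\,.
\]
\item\label{main_specht} For every $\nu \vdash n$, the cycle of the scheme $\bX^\nu_k$ is
\[
[\bX^\nu_k] = \spc(S^\nu_k) = \sum_\lambda d_{\nu\lambda} \spc(D^\lambda)\,.
\]
\item\label{main_cells} For every $\nu \vdash n$, there is a scheme $\calA^\nu \simeq \Aff^n_R$ with a morphism $\calA^\nu \to \bX^\nu$ which is an isomorphism over $\CC$. The Wronski map on $\calA^\nu_k$ is dominant if and only if $\nu$ is $p$-regular. In that case $\calA^\nu_k$ maps birationally to $Z_\nu$.
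\end{enumerate}
Furthermore:
\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item\label{main_blocks} $Z_\lambda$ and $Z_\mu$ lie in the same connected component of $\bX_k$ if and only if $D^\lambda$ and $D^\mu$ lie in the same block.
\item\label{main_mullineux} Grassmann duality, which acts on $\tau$-functions by $\p_j \mapsto (-1)^{j-1}\p_j$, sends $Z_\lambda$ to $Z_{\mull(\lambda)}$.
\end{enumerate}
\end{theorem}

Parts \ref{main_iso} and \ref{main_triangular} resemble a highest weight theory. The components play the role of weights, and each simple module has one extreme weight, of multiplicity one, which determines it. Part \ref{main_specht} and the injectivity of $\spc$ are fairly direct. The substance of the theorem is that reduction modulo $p$ creates no more components than there are simple modules, and that the leading multiplicities equal $1$. This is not formal, since a Schubert cell can break up even when its Specht module stays simple (see Proposition~\ref{prop:reducible}).

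\begin{example}
\label{ex:three}
Let $n = 3$. Besides the coefficients $e_1, e_2, e_3$ of the Wronskian, the coordinates on $\bX$ are the class sums $\varepsilon^{21}$ and $\varepsilon^3$, and the element $y := \varepsilon^2 = \sigma_{1,2}z_3 + \sigma_{1,3}z_2 + \sigma_{2,3}z_1$. Here $\sigma_{i,j}$ denotes a transposition. The three cells have the equations
\[
\begin{array}{llll}
\bX^{3}: & y = e_1\,, & \varepsilon^{21} = 3\,, & \varepsilon^3 = 2\,; \\
\bX^{21}: & y^2 = e_1^2 - 3e_2\,, & \varepsilon^{21} = 0\,, & \varepsilon^3 = -1\,; \\
\bX^{111}: & y = -e_1\,, & \varepsilon^{21} = -3\,, & \varepsilon^3 = 2\,.
\end{array}
\]
Modulo $3$, the middle cell becomes the union of the other two, which meet. Accordingly $\symgrp{3}$ has one block and two simple modules, each occurring once in $S^{21}_k$. Modulo $2$, the outer cells coincide, while the middle cell stays irreducible and disjoint from them. Accordingly there are two blocks, with simple modules of dimensions $1$ and $2$.
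\end{example}

We now describe two applications of Theorem~\ref{thm:main}.

\subsubsection{The Gaudin model modulo \texorpdfstring{$p$}{p}}

For distinct $z_1, \dots, z_n$, consider the \defn{Gaudin elements} $\zeta_i$ and the \defn{Lax matrix} $L(z,y)$:
\[
\zeta_i := \sum_{j \ne i} \frac{\sigma_{i,j}}{z_i - z_j}\,, \qquad
L(z,y)_{ij} := \begin{cases} y_i, & \text{if } i = j; \\ (z_i - z_j)^{-1}, & \text{if } i \ne j. \end{cases}
\]
Over $\CC$, the joint eigenvalues of the $\zeta_i$ are the vectors $y$ for which $L(z,y)$ is nilpotent, and they form one smooth family for each partition of $n$ \cite{MTV12}. In characteristic $p$ we obtain:

\begin{theorem}
\label{thm:gaudin}
Let $z_1, \dots, z_n \in k$ be distinct. Then $y \in k^n$ is a joint eigenvalue of $\zeta_1, \dots, \zeta_n$ on some $k[\Sn]$-module if and only if $L(z,y)$ is nilpotent. The variety of all such pairs $(z,y)$, taken modulo $\Sn$, is isomorphic to a dense open subvariety of $(\bX_k)_{\mathrm{red}}$. In particular, its irreducible components are rational, and they are in bijection with the simple $k[\Sn]$-modules.
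\end{theorem}

\subsubsection{Degrees and decomposition numbers}

Write $[\bX^\nu_k] = \sum_\mu m_{\nu\mu} Z_\mu$, and put $c_{\lambda\lambda} := 1$ and $c_{\lambda\mu} := 0$ unless $\mu \unrhd \lambda$. Theorem~\ref{thm:main} gives the factorization
\begin{equation}
\label{eq:factorization}
m_{\nu\mu} = \sum_\lambda d_{\nu\lambda}\, c_{\lambda\mu}\,.
\end{equation}

\begin{corollary}
\label{cor:numerical}
Let $\lambda \vdash n$ be $p$-regular.
\begin{enumerate}[(i)]
\item\label{num_bounds} We have $\deg Z_\lambda \le \dim D^\lambda$, and $d_{\nu\lambda} \le m_{\nu\lambda}$ for all $\nu$.
\item\label{num_projective} If $\chi^\nu$ is the character of $S^\nu_\CC$, then $\sum_\nu m_{\nu\lambda}\chi^\nu$ is the character of a projective $R[\Sn]$-module. As $\lambda$ varies, these form a $\ZZ$-basis of the group generated by projective characters.
\item\label{num_equality} Suppose that no $p$-regular $\mu$ in the block of $\lambda$ satisfies both $\mu \rhd \lambda$ and $\mull(\mu) \rhd \mull(\lambda)$. Then $\spc(D^\lambda) = Z_\lambda$ and $\dim D^\lambda = \deg Z_\lambda$.
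\end{enumerate}
\end{corollary}

We should be clear about what is not proved. Theorem~\ref{thm:main} does not determine the decomposition numbers: the matrix $(c_{\lambda\mu})$ is not always the identity, and we have no general formula for it. Nor do our results address the conjectures in real Schubert calculus which are left open in \cite{KP}.

\subsection{Earlier work}

Over $\CC$, Wilson \cite{Wil98} identified the $n$-dimensional Schubert cells with the nilpotent locus in the Calogero--Moser space. This picture was related to representations of $\Sn$ and to the Gaudin model in \cite{EG02,FG02,MTV12,Bel}. Bonnaf\'e and Rouquier \cite{BR} use generic Gaudin spectra over $\CC$ to define cellular characters of reflection groups. The characters in Corollary~\ref{cor:numerical}\ref{num_projective} are a modular analogue of theirs.

Varchenko \cite{Var} began the study of the Gaudin model modulo $p$. He treats $\mathfrak{sl}_2$ when $p$ exceeds the sum of the highest weights, and he identifies the Bethe algebra with a fibre of a Wronski map in the case corresponding to $\nu = (n-1,1)$ and $p > n+1$. Wakabayashi \cite{Wak} relates the Bethe equations modulo $p$ to dormant Miura opers. Etingof and Varchenko \cite{EV} show that Gaudin spectra govern the $p$-curvature of Knizhnik--Zamolodchikov and Dunkl connections, and they express this using the Lax matrix. Thus the first assertion of Theorem~\ref{thm:gaudin} is to be expected, and it is the easy part. We know of no earlier description of the components when $p \le n$, or of their relation to simple modules.

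The shape of our argument is borrowed from the theory of characteristic cycles. Triangularity with respect to attracting cells is used in a similar way for category $\mathcal{O}$ in \cite{BLPW}. Dominance order appears for attracting cells of Hilbert schemes in Nakajima's work \cite{Nak96}. Vilonen and Williamson \cite{VW} relate characteristic cycles of perverse sheaves to decomposition numbers. Leroux-Lapierre \cite{LL} compares characters of quiver Hecke algebras with Mirkovi\'c--Vilonen cycles. In those works the varieties are complex, whereas here the components are themselves produced by reduction modulo $p$.

\subsection{Outline}

Section~\ref{sec:background} collects the results we need on modular representations and the Calogero--Moser space. In Section~\ref{sec:cycles} we prove Theorem~\ref{thm:main}\ref{main_specht} and show that $\spc$ is injective. Section~\ref{sec:cells} contains the geometric part of the argument. There we construct the cells $\calA^\nu$ inside a smooth $R$-scheme, prove that they specialize in dominance order, and deduce the results stated above. In Section~\ref{sec:discussion} we exhibit a simple module with a reducible spectral cycle, attach formal characters to the components, and pose some problems.

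\section{Background}
\label{sec:background}

\subsection{Modular representations of \texorpdfstring{$\Sn$}{Sn}}

The Specht modules are defined over $\ZZ$, and $S^{(n)}$ is the trivial module. We use two standard results.

\begin{theorem}[{James \cite[Section 12]{Jam78}}]
\label{thm:james}
We have $d_{\nu\lambda} = 0$ unless $\lambda \unrhd \nu$, and $d_{\lambda\lambda} = 1$ for every $p$-regular $\lambda$.
\end{theorem}

The \defn{Jucys--Murphy elements} $J_i := \sum_{j<i}\sigma_{j,i}$ commute. The \defn{formal character} $\ch(M)$ of a $k[\Sn]$-module $M$ is the multiset of their joint eigenvalues on $M$, each counted with the dimension of its generalized eigenspace.

\begin{theorem}[{\cite[Theorem 5.3.1 and Section 11.2]{Kle05}}]
\label{thm:formal}
Two $k[\Sn]$-modules with the same formal character have the same composition factors.
\end{theorem}

We also recall that each class sum acts on $S^\nu$ by an integer. Two partitions lie in the same block precisely when these integers agree modulo $p$ for every class.

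\subsection{The Calogero--Moser space}

Consider quadruples $(X,Y,v,w)$, where $X$ and $Y$ are $n \times n$ matrices, $v$ is a column vector, $w$ is a row vector, and
\begin{equation}
\label{eq:CM}
XY - YX + 1 = vw\,.
\end{equation}
The \defn{Calogero--Moser space} $\calM_\CC$ is the variety of complex solutions modulo $\GL_n(\CC)$. To a quadruple over any commutative ring we associate the point
\begin{equation}
\label{eq:theta}
\theta(X,Y,v,w) := \det\big(X + \p_1 + \p_2 Y + \dots + \p_n Y^{n-1}\big) \in \bT\,.
\end{equation}

\begin{theorem}[{Wilson \cite[Sections 3, 5, and 6]{Wil98}; cf.\ \cite{FG02,MTV12,Bel}}]
\label{thm:wilson}
The map $\theta$ is an isomorphism from the reduced subvariety of $\calM_\CC$ on which $Y$ is nilpotent onto $\bigsqcup_{\nu \vdash n} \calX^\nu \subseteq \bT_\CC$.
\end{theorem}

Wilson's pair of matrices is $(X^T, -Y^T)$ in our notation, and his variables are $t_j = \p_j/j$. We use this theorem to regard each $\calX^\nu$ as a subvariety of $\calM_\CC$ as well. We let $x_\nu \in \calX^\nu$ be the point with $\theta(x_\nu) = \tau_\nu$.

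\subsection{The integral Bethe algebra}

Let $\bB^\nu$ be the image of $\bB$ in $\End(R[z] \otimes S^\nu)$.

\begin{lemma}
\label{lem:closure}
We have $\bX^\nu = \Spec \bB^\nu$ and $\bX = \Spec \bB$. The ring $\bB^\nu$ is a domain, finite over $R[z]^{\Sn}$ and of generic rank $\numsyt{\nu}$. Every irreducible component of $\bX^\nu_k$ is finite and surjective over $\calP_{n,k}$.
\end{lemma}

\begin{proof}
For general $z \in \CC^n$ the fibre of the Wronski map is reduced, so by Theorem~\ref{thm:KP} the $\varepsilon^\mu$ are simultaneously diagonalizable on $S^\nu_\CC$. Their eigenvalues fill a dense subset of $\calX^\nu$. Hence a polynomial over $R$ in the $\varepsilon^\mu$ acts as zero on $R[z] \otimes S^\nu$ if and only if it vanishes on $\calX^\nu$. This shows that $\bB^\nu$ is the coordinate ring of $\bX^\nu$. It also gives the statement about $\bB$, which acts faithfully on the sum of the modules $R[z] \otimes S^\nu$.

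The ring $\bB^\nu$ contains $R[z]^{\Sn}$ and is a submodule of a finite $R[z]^{\Sn}$-module, so it is finite. Its generic rank is the degree of the Wronski map. By going-down, every prime of $\bB^\nu$ minimal over $p$ lies over the prime $(p)$ of the normal ring $R[z]^{\Sn}$. This proves the last assertion.
\end{proof}

For $\tau \in \bT$, put
\[
g_\tau(u) := \tau(u,0,\dots,0) \qquad \text{and} \qquad h_\tau(u) := \frac{\partial \tau}{\partial \p_2}(u,0,\dots,0)\,.
\]
For the universal $\tau$-function $\sum_\mu \varepsilon^\mu \p_\mu$, the second of these is
\[
h(u) = \sum_{i<j} \sigma_{i,j} \prod_{l \ne i,j}(u+z_l)\,.
\]
The Gaudin elements can therefore be recovered from $\bB$ by the formula
\begin{equation}
\label{eq:gaudinfromh}
\zeta_i = -\,h(-z_i) \prod_{j \ne i}(z_j - z_i)^{-1}\,.
\end{equation}

\section{Spectral cycles}
\label{sec:cycles}

In this section we prove the two statements about $\spc$ which need no geometry beyond Lemma~\ref{lem:closure}.

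\subsection{Specht modules}

\begin{proposition}
\label{prop:specht}
For every $\nu \vdash n$, we have $\spc(S^\nu_k) = [\bX^\nu_k]$.
\end{proposition}

\begin{proof}
Let $O$ be the localization of $R[z]^{\Sn}$ at $(p)$. It is a discrete valuation ring with residue field $K_0$. The discriminant is a unit of $O$, so $O' := O \otimes_{R[z]^{\Sn}} R[z]$ is an unramified Galois extension of $O$ with group $\Sn$. By descent, $N := (O' \otimes S^\nu)^{\Sn}$ is a free $O$-module of rank $\numsyt{\nu}$, and $N/pN = \widetilde{S^\nu_k}$.

Now $N$ is a module over $A := O \otimes_{R[z]^{\Sn}} \bB^\nu$, which by Lemma~\ref{lem:closure} is a domain of the same rank over $O$. So $N[1/p]$ is one-dimensional over the field $A[1/p]$, and we may embed $N$ in $A$ with a quotient $C$ of finite length. Multiplication by $p$ gives an exact sequence of $A$-modules
\[
0 \to C[p] \to N/pN \to A/pA \to C/pC \to 0\,.
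\]
The outer terms have the same composition factors, and hence so do the inner ones. The multiplicity of $k(Z)$ in $A/pA$ is the length of the local ring of $\bX^\nu_k$ along $Z$, which is the coefficient of $Z$ in $[\bX^\nu_k]$.
\end{proof}

\subsection{Injectivity}

\begin{proposition}
\label{prop:injective}
The map $\spc$ is injective on $G_0(k[\Sn])$.
\end{proposition}

\begin{proof}
For indeterminates $t, a_1, \dots, a_n$, define
\[
G_M := \det\Big(t - \sum_{i=1}^n a_i z_i \zeta_i \ \Big|\ K \otimes M\Big) \in K[t,a]\,.
\]
A composition series of $\widetilde{M}$ induces a filtration of $K \otimes M = K \otimes_{K_0} \widetilde{M}$ with subquotients of the form $K \otimes_{K_0} k(Z)$. By \eqref{eq:gaudinfromh}, the $\zeta_i$ preserve this filtration, and their action on a subquotient depends only on $Z$. Hence
\begin{equation}
\label{eq:product}
G_M = \prod_Z G_Z^{\,[\widetilde{M} : k(Z)]}\,,
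\end{equation}
where $G_Z \in K[t,a]$ is monic of degree $\deg Z$ in $t$ and is independent of $M$. In particular, $\spc(M)$ determines $G_M$.

We now use the familiar degeneration of Gaudin elements to Jucys--Murphy elements (cf.\ \cite{MTV13}). The only denominators in $G_M$ are products of differences $z_i - z_j$, so we may substitute $z_i = s^{-i}$. Then
\[
z_i\zeta_i = \sum_{j \ne i} \frac{\sigma_{i,j}}{1 - s^{i-j}}
\]
is regular at $s = 0$, with value $J_i$. Thus $G_M$ determines $\det(t - \sum_i a_i J_i \mid M)$, whose linear factors give $\ch(M)$. The result follows from Theorem~\ref{thm:formal}.
\end{proof}

\section{Schubert cells modulo \texorpdfstring{$p$}{p}}
\label{sec:cells}

The goal of this section is the following lemma, whose statement involves no representation theory. We deduce Theorem~\ref{thm:main} from it in Section~\ref{sec:final}.

\begin{lemma}
\label{lem:key}
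There are schemes $\calA^\nu \simeq \Aff^n_R$ and morphisms $\calA^\nu \to \bX^\nu$, which are isomorphisms over $\CC$, with the following properties. Let $\mathcal{D}$ be the set of $\nu \vdash n$ for which the Wronski map on $\calA^\nu_k$ is dominant.
\begin{enumerate}[(i)]
\item\label{key_components} For $\nu \in \mathcal{D}$, the variety $\calA^\nu_k$ maps birationally to an irreducible component $Z_\nu$ of $\bX_k$. Every component arises in this way from exactly one $\nu$.
\item\label{key_triangular} For every $\nu \vdash n$, the cycle $[\bX^\nu_k]$ involves only components $Z_\mu$ with $\mu \unrhd \nu$. If $\nu \in \mathcal{D}$, then the coefficient of $Z_\nu$ is $1$.
\end{enumerate}
\end{lemma}

As Example~\ref{ex:three} shows, the points $\tau_\nu$ collide modulo $p$. The idea of the proof is to pass to a smooth scheme in which they stay apart, and to sort the components of $\bX_k$ by the point toward which they flow.

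\subsection{A smooth integral model}

A solution of \eqref{eq:CM} is \defn{cyclic} if the vectors $mv$ span the whole space, where $m$ runs over all words in $X$ and $Y$. Over $\CC$ this is automatic, since otherwise $YX - XY = 1$ would hold on a nonzero quotient. In characteristic $p$ it is a genuine restriction. It is the stability condition used for the Hilbert scheme of points in \cite{Nak99}.

Let $\calM$ be the $R$-scheme of cyclic solutions modulo $\GL_n$. Concretely, for each $n$-tuple of words $I = (m_1, \dots, m_n)$, let $U_I$ be the affine scheme of solutions for which $(m_1v, \dots, m_nv)$ is the standard basis. Then $\calM$ is glued from the open subschemes $U_I$, and the scheme of cyclic solutions is a principal $\GL_n$-bundle over $\calM$, trivial over each $U_I$. A point of $\calM$ over a local $R$-algebra is an isomorphism class of cyclic solutions. Formula \eqref{eq:theta} defines a morphism $\theta : \calM \to \bT_R$.

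Let $\bT^\circ \subseteq \bT_R$ be the open subscheme where the discriminant of $g_\tau$ is invertible, and let $\calM^\circ := \theta^{-1}(\bT^\circ)$.

\begin{lemma}
\label{lem:model}
The scheme $\calM$ is smooth over $R$. The map $(g,h) \circ \theta$ is an isomorphism from $\calM^\circ$ to the scheme of pairs of polynomials $(g,h)$, where $g \in \calP_n$ has invertible discriminant and $\deg h < n$. In particular, $\theta : \calM^\circ \to \bT^\circ$ is a closed embedding.
\end{lemma}

\begin{proof}
Consider the differential of $(X,Y,v,w) \mapsto XY - YX - vw$ at a cyclic solution over a field. A matrix $\xi$ which is orthogonal to its image under the trace form commutes with $X$ and $Y$ and satisfies $\xi v = 0$. By cyclicity, $\xi = 0$. So the differential is surjective, and $\calM$ is smooth.

The second assertion may be checked locally, after the \'etale base change which factors $g(u) = \det(X+u)$ as $\prod_i (u+z_i)$. The differences $z_i - z_j$ are then units, so we may take $X = \mathrm{diag}(z_1, \dots, z_n)$. The diagonal entries of \eqref{eq:CM} read $v_iw_i = 1$. Hence a unique diagonal change of basis makes every $v_i$ and $w_i$ equal to $1$. The remaining entries of \eqref{eq:CM} then say that $Y = L(z,y)$ for some $y$, and every such solution is cyclic. Finally,
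\begin{equation}
\label{eq:hy}
h(u) = \sum_i y_i \prod_{j \ne i}(u+z_j)\,,
\end{equation}
and $y \mapsto h$ is an isomorphism by Lagrange interpolation.
\end{proof}

\subsection{Limits and fixed points}

The group $\Gm$ acts on $\calM$ by $t \cdot (X,Y,v,w) := (tX, t^{-1}Y, v, w)$, and it preserves each $U_I$. Let $\kappa$ denote either $k$ or $\CC$. We say that $x \in \calM(\kappa)$ has \defn{limit} $x_0$ if the point $t \cdot x$ over $\kappa((t))$ extends to a point over $\kappa[[t]]$ with special value $x_0$.

We call a solution \defn{graded} if the underlying space has a decomposition $\bigoplus_{j \in \ZZ} W_j$ with $v \in W_0$, $XW_j \subseteq W_{j+1}$, and $YW_j \subseteq W_{j-1}$. By \eqref{eq:CM}, $w$ then vanishes on $W_j$ for $j \ne 0$, so a graded solution is a fixed point. For a word $m$, let $\wt(m)$ be the number of $X$'s minus the number of $Y$'s. For any point $x$, put
\[
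F_j(x) := \langle mv \mid \wt(m) \le j \rangle\,.
\]
If $x$ is graded, then $F_j(x) = \bigoplus_{i \le j} W_i$.

\begin{lemma}
\label{lem:limit}
A point $x \in \calM(\kappa)$ has a limit if and only if $F_j(x) = 0$ for $j \ll 0$. In this case the limit is unique and graded, with $\dim W_j = \dim F_j(x)/F_{j-1}(x)$.
\end{lemma}

\begin{proof}
By cyclicity and Nakayama's lemma, any extension of $t \cdot x$ over $\kappa[[t]]$ is given by the $\kappa[[t]]$-module generated from $v$ by $tX$ and $t^{-1}Y$. This module is
\[
\Lambda = \sum_j t^j F_j(x)[[t]] \subseteq \kappa((t))^n\,,
\]
and it is a lattice if and only if $F_j(x) = 0$ for $j \ll 0$. Suppose that it is a lattice. The operator $vw$ preserves $\Lambda$ by \eqref{eq:CM}, and $v \notin t\Lambda$, so $w(\Lambda) \subseteq \kappa[[t]]$. Hence $\Lambda$ does define an extension. Its special fibre is $\Lambda/t\Lambda = \bigoplus_j F_j(x)/F_{j-1}(x)$.
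\end{proof}

The action of $t$ multiplies the coefficient of $\p_\mu$ in \eqref{eq:theta} by $t^{n-|\mu|}$. By Theorem~\ref{thm:wilson}, every point of $\calX^\nu$ therefore has limit $x_\nu$. Conversely, if a point has a limit, then the characteristic polynomial of $t^{-1}Y$ is regular at $t = 0$, so $Y$ is nilpotent. Thus
\begin{equation}
\label{eq:attracting}
\calX^\nu = \{x \in \calM(\CC) \mid x \text{ has limit } x_\nu\}\,,
\end{equation}
and the $x_\nu$ are the only fixed points of $\calM(\CC)$. Each is its own limit, and so is graded.

The \defn{content} of the box in row $i$ and column $j$ of a diagram is $j - i$. The next lemma can be read off from Wilson's explicit matrices for $x_\nu$ \cite[Section 6]{Wil98}. We give a direct proof, which also fixes the conventions.

\begin{lemma}
\label{lem:fixed}
The point $x_\nu$ extends to a graded point of $\calM(R)$, in which the rank of $W_j$ is the number of boxes of $\nu$ of content $j$.
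\end{lemma}

\begin{proof}
Since $\tau_\nu$ has rational coefficients, $x_\nu$ is Galois invariant. So it is represented by a graded solution $(X,Y,v,w)$ over $R[1/p]$. Put $n_j := \dim W_j$. We compute $\det(s + XY)$ in two ways.

First, $Y$ is nilpotent and $\tau_\nu$ is homogeneous, so for $a \ne 0$ we have
\[
\det\big(s + X(Y+a)\big) = a^n \det\big(X + s(Y+a)^{-1}\big) = \tau_\nu(s,-s,s,\dots)\,.
\]
The right-hand side does not depend on $a$, so we may set $a = 0$. The hook-content formula for the conjugate of $\nu$ now gives
\begin{equation}
\label{eq:first}
\det(s + XY) = \prod_{b \in \nu}\big(s - \mathrm{content}(b)\big)\,.
\end{equation}

Second, let $P_j(s) := \det(s + XY \mid W_j)$. The operator $XY$ on $W_{j+1}$ and the operator $YX$ on $W_j$ have the same nonzero eigenvalues. For $j \ne 0$ we have $YX = XY + 1$ on $W_j$, and therefore
\[
P_{j+1}(s) = s^{\,n_{j+1} - n_j} P_j(s+1) \qquad \text{for all } j \ne 0\,.
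\]
Since $P_j = 1$ when $|j|$ is large, we can solve this recurrence from both ends:
\[
P_j(s) = \begin{cases}
\prod_{r \ge 1}(s-r)^{\,n_{j+r-1} - n_{j+r}}, & \text{if } j \ge 1; \\[4pt]
\prod_{r \ge 0}(s+r)^{\,n_{j-r} - n_{j-r-1}}, & \text{if } j \le 0.
\end{cases}
\]
The product over all $j$ telescopes to $\det(s + XY) = \prod_j (s-j)^{n_j}$. Comparing with \eqref{eq:first} gives the numbers $n_j$.

It remains to find a lattice. By \eqref{eq:CM}, we have $(X+u)(Y+s) + 1 = (Y+s)(X+u) + vw$. Taking determinants yields
\[
1 + w(X+u)^{-1}(Y+s)^{-1}v = \frac{\det\big(X + u + (Y+s)^{-1}\big)}{\det(X+u)} = \frac{\tau_\nu(u + s^{-1}, -s^{-2}, s^{-3}, \dots)}{u^n}\,.
\]
The coefficients of $\tau_\nu$ are the eigenvalues of the class sums on $S^\nu$, so they are integers. Hence $wX^aY^bv \in \ZZ$ for all $a, b \ge 0$. Let $\Lambda$ be the $R$-span of the vectors $X^aY^bv$, of which only finitely many are nonzero. It is graded, it is stable under $X$, and $w(\Lambda) \subseteq R$. The relation $YX = XY + 1 - vw$ and induction on $a$ show that it is stable under $Y$. Since $v$ is cyclic, $\Lambda$ is a lattice, and it defines the required point.
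\end{proof}

We write $\bar{x}_\nu \in \calM(k)$ for the reduction of $x_\nu$. A partition is determined by the contents of its boxes, so the points $\bar{x}_\nu$ are distinct.

\subsection{Attracting cells}

The following is the Bia\l ynicki-Birula theorem \cite{BB73} over the base $R$. We include the argument in the case we need.

\begin{lemma}
\label{lem:BB}
The $\bar{x}_\nu$ are the only fixed points of $\calM(k)$. For each $\nu$, there is a locally closed subscheme $\calA^\nu \simeq \Aff^n_R$ of $\calM$ such that $\calA^\nu_\CC = \calX^\nu$, and such that $\calA^\nu(k)$ is the set of points with limit $\bar{x}_\nu$.
\end{lemma}

\begin{proof}
Let $\bar{x} \in \calM(k)$ be a fixed point, and choose a chart $U_I = \Spec S$ containing it. Grade $S$ so that $f(t \cdot x) = t^{\deg f} f(x)$. The maximal ideal $\mathfrak{n}$ of $\bar{x}$ is homogeneous. Since $S$ is smooth over $R$, we can choose homogeneous elements $f_1, f_2, \dots \in \mathfrak{n}$ such that
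\begin{equation}
\label{eq:coordinates}
R[f]/(p,f)^r \longrightarrow S/\mathfrak{n}^r
\end{equation}
is an isomorphism of graded rings for every $r$. The lifts of $\bar{x}$ to $\calM(R)$ correspond to assignments of values in $pR$ to the $f_i$. A lift is fixed if and only if every $f_i$ of nonzero degree is sent to $0$. There are only finitely many fixed points over $\CC$, so no $f_i$ has degree zero, and there is exactly one fixed lift. It is some $x_\nu$, and so $\bar{x} = \bar{x}_\nu$.

Let $S'$ be the quotient of $S$ by the ideal generated by all homogeneous elements of negative degree. It is nonnegatively graded. The points of $\Spec S'$ are those which have a limit in $U_I$, and the limit is recorded by the degree-zero part $S'_0$. Let $f_+$ be the list of those $f_i$ of positive degree. By \eqref{eq:coordinates}, we have $S'/\mathfrak{n}^rS' \simeq R[f_+]/(p,f_+)^r$ for all $r$. In particular, the completed local ring of $S'_0$ at $\bar{x}$ is $R$. It follows that the kernel of the surjection $x_\nu : S'_0 \to R$ vanishes near $\bar{x}$, so that $R$ is a direct factor of $S'_0$.

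Let $S^+$ be the corresponding direct factor of $S'$. Its graded pieces are finite $R$-modules, on each of which the $\mathfrak{n}$-adic topology is the $p$-adic one. The graded map $R[f_+] \to S^+$ is an isomorphism modulo every power of the maximal ideal, so it is an isomorphism. Put $\calA^\nu := \Spec S^+$. Its points over $k$ and over $\CC$ are those with limit $\bar{x}_\nu$ and $x_\nu$, respectively. By \eqref{eq:attracting} we have $\calA^\nu_\CC = \calX^\nu$, and so the list $f_+$ has $n$ entries.
\end{proof}

Let $\calL^\nu$ be the closure of $\calA^\nu$ in $\calM$, with its reduced structure. It contains $\calA^\nu$ as an open subscheme, and its generic fibre is $\calX^\nu$. Its special fibre may be larger than $\calA^\nu_k$, but only in one direction:

\begin{lemma}
\label{lem:dominance}
We have $\calL^\nu(k) \subseteq \bigcup_{\mu \unrhd \nu} \calA^\mu(k)$.
\end{lemma}

\begin{proof}
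For $\lambda \vdash n$, let $N_j(\lambda)$ be the number of boxes of content greater than $j$. By Lemmas~\ref{lem:limit} and~\ref{lem:fixed}, every $x \in \calX^\nu$ satisfies $\dim F_j(x) = n - N_j(\nu)$. An upper bound on $\dim F_j$ is expressed by the vanishing of minors. Hence every $x \in \calL^\nu(k)$ satisfies
\[
\dim F_j(x) \le n - N_j(\nu) \qquad \text{for all } j\,.
\]
The right-hand side is zero for $j \le -n$, so $x$ has a limit. By Lemma~\ref{lem:BB}, this limit is some $\bar{x}_\mu$, and $x \in \calA^\mu(k)$. Then $\dim F_j(x) = n - N_j(\mu)$, and so $N_j(\mu) \ge N_j(\nu)$ for all $j$.

These inequalities imply that $\mu \unrhd \nu$. Indeed, fix $r \ge 1$, take $j := \mu_r - r$, and put $a_i := \max(i+j, 0)$. For any partition $\lambda$ we have $N_j(\lambda) = \sum_i \max(\lambda_i - a_i, 0)$. Since $\mu_i \ge a_i$ for $i \le r$ and $\mu_i < a_i$ for $i > r$, we obtain
\[
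\sum_{i \le r}(\mu_i - a_i) = N_j(\mu) \ge N_j(\nu) \ge \sum_{i \le r}(\nu_i - a_i)\,. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
The morphism $\calA^\nu \to \bX^\nu$ is the restriction of $\theta$. A closed embedding commutes with taking closures, so by Lemma~\ref{lem:model}, $\theta$ gives an isomorphism of $R$-schemes
\begin{equation}
\label{eq:compare}
\calL^\nu \cap \calM^\circ \simeq \bX^\nu \cap \bT^\circ\,.
\end{equation}

If $\nu \in \mathcal{D}$, then $\calA^\nu_k$ meets $\calM^\circ$. Conversely, suppose that $\calA^\nu_k$ meets $\calM^\circ$. Then \eqref{eq:compare} identifies a dense open subscheme of $\calA^\nu_k \simeq \Aff^n_k$ with an open subscheme of $\bX^\nu_k$. The closure of the latter is a component $Z_\nu$, birational to $\calA^\nu_k$, along which $\bX^\nu_k$ is generically reduced. By Lemma~\ref{lem:closure}, $Z_\nu$ dominates $\calP_{n,k}$, so $\nu \in \mathcal{D}$. The cells $\calA^\nu_k$ are pairwise disjoint and $\theta$ is injective on $\calM^\circ$, so the components $Z_\nu$ are distinct.

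Finally, let $Z$ be any component of $\bX^\nu_k$. It meets $\bT^\circ$ by Lemma~\ref{lem:closure}. By \eqref{eq:compare} and Lemma~\ref{lem:dominance}, the set $Z \cap \bT^\circ$ is covered by the $Z_\mu$ with $\mu \in \mathcal{D}$ and $\mu \unrhd \nu$. Hence $Z$ is one of them.
\end{proof}

\subsection{Final steps in the proof of Theorem~\ref{thm:main}}
\label{sec:final}

\subsubsection{Identifying the components}

Part \ref{main_specht} is Proposition~\ref{prop:specht}. Together with Lemma~\ref{lem:key}, it shows that the cycles $\spc(S^\nu_k)$ for $\nu \in \mathcal{D}$ are related to the components $Z_\nu$ by a unitriangular integer matrix. So $\spc$ is surjective, and by Proposition~\ref{prop:injective} it is an isomorphism.

We claim that $\mathcal{D}$ is the set of $p$-regular partitions. Consider the following condition on $\nu$:
\begin{equation}
\label{eq:new}
[S^\nu_k] \text{ is not in the span of the classes } [S^\mu_k] \text{ with } \mu \rhd \nu\,.
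\end{equation}
By Theorem~\ref{thm:james}, that span has basis $\{[D^\mu] \mid \mu \rhd \nu,\ \mu \text{ is $p$-regular}\}$, and so \eqref{eq:new} holds if and only if $\nu$ is $p$-regular. By Lemma~\ref{lem:key}\ref{key_triangular}, the image of the span under $\spc$ has basis $\{Z_\mu \mid \mu \rhd \nu,\ \mu \in \mathcal{D}\}$, and so \eqref{eq:new} holds if and only if $\nu \in \mathcal{D}$. This proves the claim. The opening assertion of the theorem and parts \ref{main_iso} and \ref{main_cells} follow.

By Theorem~\ref{thm:james} again, $[D^\lambda] - [S^\lambda_k]$ is an integer combination of the classes $[S^\mu_k]$ with $\mu \rhd \lambda$. Applying $\spc$ gives part \ref{main_triangular}. The coefficients $c_{\lambda\mu}$ are nonnegative because they count composition factors.

\subsubsection{Blocks and duality}

When $|\mu| = n$, the element $\varepsilon^\mu$ is a class sum, so it is constant on $\bX^\nu$, with value its eigenvalue on $S^\nu$. Hence $\bX^\nu_k$ and $\bX^{\nu'}_k$ are disjoint if $\nu$ and $\nu'$ lie in different blocks. On the other hand, $\bX^\nu$ is preserved by the maps $\varepsilon^\mu \mapsto t^{n-|\mu|}\varepsilon^\mu$ for $t \in \Aff^1$. These connect every point of $\bX^\nu_k$ to the reduction of $\tau_\nu$, which depends only on the block of $\nu$. Since $Z_\lambda \subseteq \bX^\lambda_k$, this proves part \ref{main_blocks}.

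The automorphism $\sigma \mapsto \sgn(\sigma)\sigma$ multiplies $\varepsilon^\mu$ by $(-1)^{|\mu| - \ell(\mu)}$, so it acts on $\bX$ as Grassmann duality (cf.\ \cite[Section 5.3]{KP}). Say that it sends $Z_\lambda$ to $Z_{\pi(\lambda)}$. It carries $\spc(M)$ to $\spc(M \otimes \sgn)$, and therefore
\begin{equation}
\label{eq:symmetry}
c_{\mull(\lambda)\pi(\mu)} = c_{\lambda\mu}\,.
\end{equation}
Taking $\mu = \lambda$ gives $\pi(\lambda) \unrhd \mull(\lambda)$ for all $\lambda$. A permutation of a finite poset which moves every element weakly upward is the identity, so $\pi = \mull$. This proves part \ref{main_mullineux}, and completes the proof of Theorem~\ref{thm:main}. \qed

\subsubsection{Proofs of the applications}

\begin{proof}[Proof of Theorem~\ref{thm:gaudin}]
Let $\calN \subseteq \calM^\circ$ be the subscheme defined by $\det(s + Y) = s^n$. In the coordinates $(z,y)$ of Lemma~\ref{lem:model}, it is cut out by $n$ polynomials in $y$ whose leading forms are $e_1(y), \dots, e_n(y)$. The polynomial ring in $y$ is free over the subring generated by such polynomials, so $\calN$ is flat over $R$. As a set, $\calN$ is therefore the closure of its generic fibre. By Theorem~\ref{thm:wilson} and \eqref{eq:compare}, $\theta$ identifies $(\calN_k)_{\mathrm{red}}$ with $(\bX_k)_{\mathrm{red}} \cap \bT^\circ$, which is dense in $\bX_k$ by Lemma~\ref{lem:closure}.

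Next, $R[z][\Sn]$ is a faithful finite $\bB$-module, so its support is all of $\bX$. Let $g \in \calP_n(k)$ have distinct roots. The fibre of this module over $g$ is a sum of copies of $k[\Sn]$, one for each ordering $z$ of the roots of $g(-u)$. The diagonal action of $\Sn$ identifies these copies as $\bB$-modules. Hence, for any one ordering, the eigenvalues of $\bB$ on $k[\Sn]$ are exactly the points of $\bX_k$ over $g$.

By \eqref{eq:gaudinfromh} and \eqref{eq:hy}, the element $\zeta_i$ takes the value $-y_i$ at the point $(z,y)$. The sign does not affect nilpotency, since $L(z,-y) = -L(z,y)^T$. Every simple module occurs in $k[\Sn]$, so the first two assertions follow. The last one follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:numerical}]
We have $\dim D^\lambda = \sum_\mu c_{\lambda\mu} \deg Z_\mu$, which with \eqref{eq:factorization} gives part \ref{num_bounds}. By Brauer reciprocity, the indecomposable projective characters are $\Phi_\mu = \sum_\nu d_{\nu\mu}\chi^\nu$. Hence $\sum_\nu m_{\nu\lambda}\chi^\nu = \sum_\mu c_{\mu\lambda}\Phi_\mu$, and part \ref{num_projective} follows because $(c_{\mu\lambda})$ is nonnegative and unitriangular.

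For part \ref{num_equality}, suppose that $c_{\lambda\mu} \ne 0$ with $\mu \ne \lambda$. The class sums act on $D^\lambda$ by scalars, which must be their values on $Z_\mu$, so $\mu$ lies in the block of $\lambda$. We have $\mu \rhd \lambda$, and also $\mull(\mu) \rhd \mull(\lambda)$ by \eqref{eq:symmetry}. This contradicts the hypothesis.
\end{proof}

\section{Discussion and open problems}
\label{sec:discussion}

\subsection{A reducible spectral cycle}

Over $\CC$, each simple module sees exactly one component. It is tempting to guess that the same holds modulo $p$, which would make $\dim D^\lambda$ the degree of a Wronski map for every $\lambda$. This is false:

\begin{proposition}
\label{prop:reducible}
Let $p = 3$ and $n = 8$. Then $Z_{(8)}$ occurs in $\spc(D^{(5,3)})$.
\end{proposition}

\begin{proof}
In each column of the diagram of $(5,3)$, the hook lengths have the same $3$-adic valuation. So $S^{(5,3)}_k = D^{(5,3)}$ by \cite[Section 23]{Jam78}. By Theorem~\ref{thm:main}\ref{main_specht}, it suffices to show that $Z_{(8)} \subseteq \bX^{(5,3)}_k$.

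For $a_i, b_i \in R$, consider $V = \langle P, Q \rangle \in \calX^{(5,3)}$, where
\[
P = u^6 + a_0 + 3(a_1u + a_2u^2 + a_4u^4 + a_5u^5)\,, \qquad Q = u^3 + b_0 + 3(b_1u + b_2u^2)\,.
\]
Both $P'$ and $Q'$ are divisible by $3$, and $g := \Wr(V) = \frac13(QP' - PQ')$ lies in $R[u]$. Since $\bX^{(5,3)}$ is finite over $\calP_{n,R}$, the function $\tau_V$ is an $R$-point of $\bX^{(5,3)}$. Writing $x = u^3$, we find that modulo $3$,
\begin{align*}
g \equiv {} & u^2(x^2 + 2b_0x - a_0) + 2u\big((x+b_0)(a_2 + a_5x) - b_2(x^2 + a_0)\big) \\
& + \big((x+b_0)(a_1 + a_4x) - b_1(x^2 + a_0)\big)\,.
\end{align*}
When $b_0^2 + a_0 \not\equiv 0$, the last two brackets are arbitrary polynomials of degree at most $2$ in $x$. Thus a general element of $\calP_8(k)$ arises in this way.

The space $V$ is the kernel of the operator $g\partial_u^2 - g'\partial_u + \frac13(Q'P'' - P'Q'')$. By \cite[Sections 2.4 and 4.3]{KP}, its last coefficient is the eigenvalue at $V$ of
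\[
\sum_{i<j}(1 - \sigma_{i,j})\prod_{l \ne i,j}(u+z_l)\,.
\]
This coefficient is divisible by $3$. So modulo $3$, the polynomial $h_{\tau_V}$ agrees with the eigenvalue of $h(u)$ on the trivial module. Points of $\bX_k \cap \bT^\circ$ are determined by $(g,h)$, by Lemma~\ref{lem:model}. Hence the general point of $Z_{(8)}$ is the reduction of some $\tau_V$, as required.
\end{proof}

\subsection{Formal characters of components}

By Theorem~\ref{thm:main}\ref{main_iso}, each component $Z$ is the spectral cycle of a unique virtual module, of dimension $\deg Z$. By Proposition~\ref{prop:reducible}, this need not be an actual module. It nevertheless behaves like one in the following sense:

\begin{proposition}
\label{prop:positive}
For every component $Z$, the formal character of $\spc^{-1}(Z)$ has nonnegative coefficients.
\end{proposition}

\begin{proof}
The polynomial $G_Z$ in \eqref{eq:product} is a monic factor of some $G_M$. A monic factor of a monic polynomial over a normal domain has its coefficients in that domain. So we may substitute $z_i = s^{-i}$ in $G_Z$, and by the same principle we may then set $s = 0$. The result divides $\det(t - \sum_i a_iJ_i \mid M)$. It is therefore a product of linear factors, which defines a multiset $\ch(Z)$. By \eqref{eq:product}, we have $\ch(M) = \sum_Z [\widetilde{M} : k(Z)]\ch(Z)$ for every module $M$. Hence $\ch(Z)$ is the formal character of $\spc^{-1}(Z)$.
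\end{proof}

Thus $G_0(k[\Sn])$ has a basis with nonnegative formal characters in which every module has nonnegative coordinates, and which is in general different from the basis of simple modules. The sum of these Grothendieck groups over all $n$ is a form of the basic representation of $\widehat{\mathfrak{sl}}_p$ \cite{Kle05}. The analogy with \cite{LL} suggests the following:

\begin{problem}
Is the basis $(Z_\lambda)$ a Mirkovi\'c--Vilonen basis of the basic representation? Find a rule for the multiplicities $m_{\nu\lambda}$ or the degrees $\deg Z_\lambda$.
\end{problem}

\subsection{Separability and Hecke algebras}

The multiplicity one in Theorem~\ref{thm:main}\ref{main_triangular} is a statement over the field $K_0$. It yields one-dimensional generalized eigenspaces over an algebraic closure exactly when the Wronski map on $Z_\lambda$ is separable. Example~\ref{ex:three} shows that this can fail for $p = 2$.

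\begin{problem}
Is the Wronski map on $Z_\lambda$ separable whenever $p$ is odd?
\end{problem}

Finally, the Hecke algebra of $\Sn$ at a complex primitive $e$th root of unity has simple modules indexed by the $e$-regular partitions. It would be interesting to know whether they classify the components of the spectrum of the corresponding XXZ transfer matrices. A multiplicative version of \eqref{eq:CM} is the natural candidate to replace $\calM$.

\end{document}
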